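\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sS}{\mathsf S}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sL}{\mathsf L}
\newcommand{\sd}{\mathsf d}
\newcommand{\pp}{\mathsf p}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
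\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title{\bf Lasry--Lions monotonicity and master equations\\ with controlled common noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider mean field games in which each player controls the drift, the private volatility and the exposure to a common noise. The master equation is then fully nonlinear in $\pa_{xx}V$ and in $\pa_{x\mu}V$, and the coefficient of $\pa_{\mu\mu}V$ depends on these two derivatives. We prove that it has a unique classical solution on every time horizon, and that this solution is smooth, when the state space is the circle, the private noise is nondegenerate and the couplings are smooth and Lasry--Lions monotone. The common noise may have any dimension. We assume no convexity in the state, no smallness, no strict concavity of the Hamiltonian and no a priori regularity of the value function. The main step is a regularity estimate for the fully nonlinear stochastic HJB equation of the game, obtained by coupling two optimal trajectories and by hole filling in time.
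\end{abstract}

\noindent{\bf Keywords.} Mean field games, controlled common noise, master equation, stochastic HJB equation.

\medskip
\noindent{\it 2020 AMS Mathematics subject classification:} 35Q89, 35R15, 49N80, 60H15, 91A16

\section{Introduction}

Mean field games (MFGs), which originate in the works of Huang-Malham\'e-Caines \cite{HMC} and Lasry-Lions \cite{LL}, describe Nash equilibria among many small players; see Carmona-Delarue \cite{CD} for a systematic account. Under a common noise the distribution of the players is random, and the natural description of the game is the master equation of Lions \cite{Li}. In many models the exposure to the common noise is itself a decision. An investor who chooses a position in a stock, for instance, chooses the coefficient of the market noise in her wealth. The state then follows
\[
dX_s=b\,ds+\sigma\,dB_s+\beta\cdot dW_s,
\]
where $B$ is private, $W$ is common, and all three coefficients are controlled.

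With a one dimensional state and a Hamiltonian $H(x,\theta)$, $\theta=(z,\gamma,q)\in\R\times\R\times\R^n$, the master equation of such a game reads
\begin{equation}\label{master}
\begin{gathered}
\pa_tV+H(x,\Theta)+F(x,\mu)+\cN_\kappa V=0,\qquad V(T,x,\mu)=G(x,\mu),\\
\Theta:=(V_x,V_{xx},Q),\qquad \kappa=(b,a,\beta):=H_\theta(x,\Theta),\\
Q(t,x,\mu)=\int\pa_{x\mu}V(t,x,\mu,y)\,\beta(t,y,\mu)\,\mu(dy),
\end{gathered}
\end{equation}
where, omitting the variables $(t,\mu)$,
\[
\cN_\kappa V(x):=\int\big[b(y)\pa_\mu V(x,y)+a(y)\pa_{y\mu}V(x,y)\big]\mu(dy)
+\frac12\iint\beta(y)\cdot\beta(y')\,\pa_{\mu\mu}V(x,y,y')\,\mu(dy)\mu(dy').
\]
The last line of \eqref{master} is an implicit equation for $Q$, since the best exposure of one player depends on the exposures of all the others.

When only the drift is controlled, global classical solutions are known under Lasry--Lions monotonicity, see Cardaliaguet-Delarue-Lasry-Lions \cite{CDLL}, Chassagneux-Crisan-Delarue \cite{CCD} and \cite{CD}, and under displacement monotonicity, see Gangbo-M\'esz\'aros-Mou-Zhang \cite{GMMZ}. Our starting point is the work of Mou-Zhang-Zhou \cite{MZZ1}, who obtained a global classical solution with a controlled private volatility and no common noise. They assume Lasry--Lions monotonicity, locally uniform concavity of $H$, and a priori bounds on four derivatives of the solution of the HJB equation. Their general local theory \cite{MZZ2} allows a common noise. It requires a forward diffusion coefficient that does not depend on the martingale integrand, and a controlled $\beta$ does depend on it.

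The main result of this paper, Theorem \ref{thm-global}, is that \emph{under Lasry--Lions monotonicity the master equation \eqref{master} on the circle has a unique classical solution for every $T$, and this solution is smooth.} All hypotheses are explicit conditions on $H,F,G$. As consequences, the game has a unique equilibrium, given by a feedback, and this feedback is a $C/N$-Nash equilibrium of the $N$-player game. We know of no earlier general result on global classical solutions of \eqref{master} under Lasry--Lions monotonicity.

Control of $\beta$ creates a difficulty that control of $\sigma$ does not. Along an equilibrium, the value $u$ solves Peng's stochastic HJB equation \cite{P} in its general form, which is nonlinear both in $u_{xx}$ and in the gradient $v_x$ of the martingale integrand. The noise cannot be removed by a translation as in \cite{CDLL}, and the classical Evans--Krylov theory does not apply. The general theory for this equation is one of viscosity solutions, see Qiu \cite{Q1,Q2}. Moreover, the usual proof first obtains regularity in $x$ and then uses it to turn monotonicity into a Lipschitz bound in $\mu$. Here this is circular, because the feedback contains $Q$, which is a derivative in $\mu$.

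We break the circle as follows. Two optimal players with the same common noise and independent private noises meet quickly. This coupling argument, in the spirit of Lindvall-Rogers \cite{LR}, bounds $V_{xx}$. Along an optimal trajectory, $V_{xx}$ is then a bounded solution of a scalar quadratic BSDE, so the energy
\[
\cE(\delta)=\E\int_t^{t+\delta}|\Theta_x(s,X_s,m_s)|^2ds
\]
is bounded, as in Kobylanski \cite{Ko}. With this information, monotonicity gives H\"older continuity of $V$ in $\mu$. The key observation is that such a weak modulus already forces
\[
\cE(\delta^{13})\le C\big[\cE(\delta)-\cE(\delta^{13})\big]+C\sqrt\delta .
\]
Indeed, if little energy is spent between the two time scales, then by coupling $V_{xx}$ is close to a spatial average of itself, and this average has no time to move on the shorter scale. Widman's hole filling \cite{W}, which Xing-\v Zitkovi\'c \cite{XZ} used for Markovian quadratic BSDEs, now shows that $\cE(\delta)\to0$ uniformly. The linearized equations therefore have sliceable BMO coefficients, in the sense used by Delbaen-Tang \cite{DT}, and the remaining estimates close.

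Among other works on MFGs with volatility control, Lacker \cite{La} and Barrasso-Touzi \cite{BT} construct relaxed equilibria. Chowdhury-Jakobsen-Krupski \cite{CJK} and Ignazio-Ricciardi \cite{IR} study the fully nonlinear MFG system without common noise, and Bensoussan-Huang-Tang-Yam \cite{BHTY} treat a master equation with controlled degenerate diffusion. For controlled common noise, Jackson-Tangpi \cite{JT} and Bayraktar-Horikawa \cite{BH} prove well-posedness of the Pontryagin system and convergence of open loop equilibria under conditions of displacement type, without solving a master equation. Portfolio games with special payoffs are solved by Lacker-Zariphopoulou \cite{LZ} and by Souganidis-Zariphopoulou \cite{SZ1,SZ2}. The latter also write the master equation together with a compatibility condition, as in \eqref{master}.

Section \ref{sect-pre} collects linear estimates, and Section \ref{sect-MFG} describes the game and its forward-backward system. The results are stated in Section \ref{sect-main}. Section \ref{sect-global} contains the a priori estimates and proves the global theorem, granted the local one. Uniqueness is proved in Section \ref{sect-unique} and the local theorem in Section \ref{sect-local}. Three technical lemmas are proved in the Appendix.

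\section{Linear equations and BMO estimates}\label{sect-pre}

\subsection{The basic setting}

Let $\T=\R/\mathbb Z$ and let $\cP$ be the compact set of probability measures on $\T$. We write $\HH^k$, $k\in\mathbb Z$, for the Sobolev spaces on $\T$, $\|\cdot\|_k$ for their norms, $|\cdot|_\infty$ for the sup norm, and $\HH_0^{-k}$ for the elements of $\HH^{-k}$ of total mass zero. For $\varrho$ of mass zero put $|\varrho|_*:=\sup\{\la\varphi,\varrho\ra:|\varphi_x|\le1\}$. Then $\|\varrho\|_{-2}\le C|\varrho|_*$, and $|\mu-\nu|_*$ is the $1$-Wasserstein distance. Finite measures embed in $\HH^{-1}$, and each $\|\cdot\|_{-k}$, $k\ge1$, induces the weak topology on $\cP$.

A function $U(x,\mu)$ is regarded as a map $\mu\mapsto U(\mu)=U(\cdot,\mu)$. We write $DU(\mu)\varrho=\int\frac{\delta U}{\delta\mu}(\cdot,\mu,y)\varrho(dy)$ for its linear functional derivative and $\pa_\mu U=\pa_y\frac{\delta U}{\delta\mu}$ for its Lions derivative.

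\begin{defn}
$U$ is \emph{smooth} if, for all $i\ge0$ and $k\ge1$, $D^iU$ exists and is continuous from $\cP$ into the bounded $i$-linear maps $(\HH_0^{-k})^i\to\HH^k$. It is \emph{monotone} if $\la U(\mu)-U(\nu),\mu-\nu\ra\ge0$ for all $\mu,\nu\in\cP$.
\end{defn}

For smooth $U$, monotonicity is equivalent to $\la DU(\mu)\varrho,\varrho\ra\ge0$ for all distributions $\varrho$ of mass zero. This is clear for smooth $\varrho$ and for $\mu$ with a smooth positive density, and follows in general by approximation. We call a linear operator with this property monotone. The choice $\varrho=-\pa_x(\eta_1\mu)+\pa_{xx}(\eta_2\mu)$ gives the second-order Lasry--Lions condition of \cite{MZZ1}.

Let $W$ be an $n$-dimensional Brownian motion with augmented filtration $(\cF_s)$. Let $B,B'$ be scalar Brownian motions, with $W,B,B'$ independent. The filtration $(\mathcal G_s)$ is generated by $W,B,B'$ and an independent atomless $\sigma$-field, and $\E_s:=\E[\,\cdot\,|\mathcal G_s]$. Random fields on $\T$ are always $(\cF_s)$-progressively measurable.

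Fix $c_0>0$. For $k\ge1$, a random field $\kappa=(b,a,\beta)$ is a \emph{$k$-regular coefficient} if $a\ge c_0+\frac12|\beta|^2$ and $|\kappa_x|_\infty+\|\kappa\|_k$ is essentially bounded in $(s,\omega)$. It defines the diffusion
\begin{equation}\label{SDE}
dX_s=b_s(X_s)ds+\sigma_s(X_s)dB_s+\beta_s(X_s)\cdot dW_s,\qquad\sigma:=(2a-|\beta|^2)^{1/2}.
\end{equation}
The conditional law $m_s$ of $X_s$ given $\cF_s$ satisfies
\begin{equation}\label{mHolder}
\E_s|m_{s+\delta}-m_s|_*^2\le C\delta,
\end{equation}
where $C$ depends only on $T$ and $\sup|\kappa|$. For smooth $U$, It\^o's formula \cite[Vol.~II, Ch.~4]{CD} reads
\begin{equation}\label{Ito}
dU(m_s)=\cN_\kappa U(m_s)\,ds-DU(m_s)\pa_x(\beta_sm_s)\cdot dW_s.
\end{equation}

\subsection{Linear SPDEs}

For a pair $\Phi=(\phi,\psi)$ and a triple $w=(w^1,w^2,w^3)$, where $\psi$ and $w^3$ are $\R^n$-valued, set
\[
J\Phi:=(\phi_x,\phi_{xx},\psi_x),\qquad J^*[w]:=(-\pa_xw^1+\pa_{xx}w^2)\,ds-\pa_xw^3\cdot dW_s .
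\]
On $[t,T]$ we consider the equations
\begin{align}
d\phi&=-(\kappa\cdot J\Phi+f)\,ds+\psi\cdot dW_s,&\phi_T&=g,\label{back}\\
d\rho&=J^*[\kappa\rho+e],&\rho_t&=\varrho,\label{for}
\end{align}
where $g$ is $\cF_T$-measurable and $\varrho$ is $\cF_t$-measurable. A solution \emph{at level $j$} is one for which the corresponding quantity below has finite expectation:
\[
\nn{\Phi}_j^2:=\sup_s\|\phi_s\|_j^2+\int_t^T(\|\phi_s\|_{j+1}^2+\|\psi_s\|_j^2)ds,\qquad
\nn{\rho}_{-j}^2:=\sup_s\|\rho_s\|_{-j}^2+\int_t^T\|\rho_s\|_{1-j}^2ds .
\]

\begin{lem}\label{lem-lin}
Let $\kappa$ be $k$-regular, $1\le j\le k+1$, and $f=f_1+f_2$. Whenever the right sides below are integrable, \eqref{back} and \eqref{for} have unique solutions at level $j$, and
\begin{align*}
\E_t\nn{\Phi}_j^2&\le C\E_t\Big[\|g\|_j^2+\int_t^T\|f_1\|_{j-1}^2ds+\Big(\int_t^T\|f_2\|_jds\Big)^2\Big],\\
\E_t\nn{\rho}_{-j}^2&\le C\E_t\Big[\|\varrho\|_{-j}^2+\int_t^T\|e\|_{1-j}^2ds\Big],
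\end{align*}
\begin{equation}\label{dual}
\E_t\Big[\la g,\rho_T\ra+\int_t^T\la f,\rho\ra ds\Big]=\la\phi_t,\varrho\ra+\E_t\int_t^T\la J\Phi,e\ra ds.
\end{equation}
If $\kappa$ is $k$-regular for every $k$, the estimate for $\rho$ also holds in $L^p(\Omega)$ for every $p\ge2$, and up to any stopping time.
\end{lem}

The proof is in the Appendix. The conditional law $m$ above solves \eqref{for} at level $2$ with $e=0$.

Next we couple the two equations:
\begin{equation}\label{LS}
\begin{cases}
d\rho=J^*[\kappa\rho-\sS J\Phi+e],&\rho_t=\varrho,\\
d\phi=-(\kappa\cdot J\Phi+\sF\rho+f)\,ds+\psi\cdot dW_s,\quad&\phi_T=\sG\rho_T+g.
\end{cases}
\end{equation}
Here $\varrho$ has mass zero, and $\sS_s$ is a measure on $\T$ with values in the nonnegative symmetric matrices and with uniformly bounded mass. The operators $\sF_s,\sG$ are monotone and are uniformly bounded from $\HH_0^{-l}$ to $\HH^l$ for each $l$. We call $(e,f,g)$ the \emph{inputs}, and we put
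\[
\Gamma_j:=\|g\|_j^2+\int_t^T(\|e\|_{1-j}^2+\|f\|_{j-1}^2)ds .
\]
The next lemma is the duality argument of \cite{LL,CDLL} in our setting.

\begin{lem}\label{lem-LS}
Let $\kappa$ be $k$-regular and $2\le j\le k+1$. Then \eqref{LS} has a unique solution at level $j$, and
\begin{equation}\label{LSest}
\E_t\big[\nn{\rho}_{-j}^2+\nn{\Phi}_j^2\big]\le C\big(\|\varrho\|_{-j}^2+\E_t\Gamma_j\big).
\end{equation}
If the inputs vanish, then
\begin{equation}\label{diss}
\mathcal D:=\E_t\int_t^T\la J\Phi,\sS J\Phi\ra ds\le\la\phi_t,\varrho\ra .
\end{equation}
\end{lem}

\begin{proof}
Let $A^2$ be the left side of \eqref{LSest} and $I^2:=\|\varrho\|_{-j}^2+\E_t\Gamma_j$. By Cauchy--Schwarz, the total variation of $\sS J\Phi$ is at most $C\la J\Phi,\sS J\Phi\ra^{1/2}$. Lemma \ref{lem-lin}, applied first to $\rho$ and then to $\Phi$, gives $A^2\le C(I^2+\mathcal D)$. In \eqref{dual} the terms $\la\sF\rho,\rho\ra$ and $\la\sG\rho_T,\rho_T\ra$ are nonnegative. Dropping them gives $\mathcal D\le CIA$, and gives \eqref{diss} if the inputs vanish. Hence $A\le CI$.

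The constant is the same for $\lambda\sS$, $0\le\lambda\le1$, and the system decouples at $\lambda=0$. Existence follows by the method of continuity.
\end{proof}

\subsection{BMO estimates}

For a progressive process $\Lambda$ and $I=[r,r']$, let $[\Lambda]_I^2:=\sup_{s\in I}\big\|\E_s\int_s^{r'}|\Lambda|^2\big\|_{L^\infty}$. We omit $I$ when it is the whole time interval. For continuous adapted $Y$ and progressive $Z$,
\begin{equation}\label{BMO}
\E\int_I|\Lambda|^2|Y|^2\le[\Lambda]_I^2\,\E\sup_I|Y|^2,\qquad
\E\Big(\int_I|\Lambda||Z|\Big)^2\le C[\Lambda]_I^2\,\E\int_I|Z|^2 .
\end{equation}
The first inequality follows by integrating by parts against the running maximum of $|Y|^2$. For the second, in which $C$ is universal, see \cite[Section 1]{DT}.

We also use Garsia's lemma \cite[Ch.~VI]{DM}. If $A$ is continuous, adapted and increasing on $I$, with $A_r=0$ and $\E_s[A_{r'}-A_s]\le\E_s\Gamma$ for all $s\in I$, then $\|A_{r'}\|_{L^p}\le p\|\Gamma\|_{L^p}$ for $p\ge1$.

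\begin{lem}\label{lem-slice}
Let $dY=-h\,ds+Z\cdot d(B,W)$ on $[t,T]$, with $|h|\le\Lambda(|Y|+|Z|)+\ell$. Assume that $[\Lambda]_I\le\e(|I|)$ for every interval $I$, where $\e(0+)=0$. Then
\[
\E\Big[\sup|Y|^2+\int_t^T|Z|^2\Big]\le C\,\E\Big[|Y_T|^2+\Big(\int_t^T\ell\Big)^2\Big]
\]
whenever the left side is finite. The constant depends only on $T$ and $\e(\cdot)$.
\end{lem}

\begin{proof}
On $I=[r,r']$ we have $\E[\sup_I|Y|^2+\int_I|Z|^2]\le C\E[|Y_{r'}|^2+(\int_I|h|)^2]$. If $I$ is short, the term containing $\Lambda$ is absorbed by \eqref{BMO}. Iterate over a partition of $[t,T]$.
\end{proof}

\section{Mean field games with controlled common noise}\label{sect-MFG}

Let $b,\sigma,\beta,L$ be measurable functions of the state $x$ and the control $\alpha$, with $\sigma\ge0$ and with $\sigma,\beta$ bounded. Put $\mathsf k:=(b,\frac12(\sigma^2+|\beta|^2),\beta)$ and
\begin{equation}\label{Ham}
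H(x,\theta):=\min_\alpha\big[\mathsf k(x,\alpha)\cdot\theta+L(x,\alpha)\big].
\end{equation}
We assume that the minimum is attained at a measurable $\alpha^*(x,\theta)$. When $H$ is differentiable, every minimizer satisfies $\mathsf k(x,\alpha)=H_\theta(x,\theta)$.

Fix $(t,\mu)$ and a $\mathcal G_0$-measurable $\xi$ with law $\mu$. A \emph{strategy} is a $(\mathcal G_s)$-progressive pair $(\alpha,X)$ such that
\[
dX_s=b(X_s,\alpha_s)ds+\sigma(X_s,\alpha_s)dB_s+\beta(X_s,\alpha_s)\cdot dW_s,\qquad X_t=\xi,
\]
with $b(X,\alpha)$ and $L(X,\alpha)$ integrable. Its cost against a random flow $m$ is
\[
\cJ(\alpha;m):=\E\Big[G(X_T,m_T)+\int_t^T\big(L(X_s,\alpha_s)+F(X_s,m_s)\big)ds\Big].
\]
It is an \emph{equilibrium} if it minimizes $\cJ(\cdot\,;m)$ when $m_s$ is the conditional law of $X_s$ given $\cF_s$.

Dynamic programming leads to the MFG system
\begin{equation}\label{MFG}
\begin{cases}
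dm=J^*[\kappa m],&m_t=\mu,\\
du=-\big(H(\cdot,\theta)+F(m)\big)ds+v\cdot dW_s,\quad&u_T=G(m_T),\\
\theta=J(u,v)=(u_x,u_{xx},v_x),&\kappa=H_\theta(\cdot,\theta).
\end{cases}
\end{equation}
If $u_s=V(s,m_s)$, then \eqref{Ito} gives $v=-DV\pa_x(\beta m)$ and turns \eqref{MFG} into \eqref{master}.

\begin{defn}
A \emph{classical solution} of \eqref{master} is a continuous pair $(V,Q)$ for which all the derivatives appearing in \eqref{master} exist and are jointly continuous, and \eqref{master} holds. It is \emph{smooth} if $V$ and $Q$ have jointly continuous derivatives of all orders in all variables.
\end{defn}

\begin{defn}\label{def-reg}
The interval $[t_0,T]$ is \emph{regular, with bound $M$}, if for every $(t,\mu)\in[t_0,T]\times\cP$ the system \eqref{MFG} has a solution adapted to the increments of $W$ after $t$, with $m$ continuous in $\cP$, $\E\nn{(u,v)}_2^2<\infty$, and $|\theta|_\infty+|\theta_x|_\infty\le M$.
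\end{defn}

Given two such solutions, put $(m_\lambda,\theta_\lambda):=\lambda(m,\theta)+(1-\lambda)(m',\theta')$. Their difference solves \eqref{LS} with zero inputs and with the coefficients
\begin{equation}\label{avg}
(\bar\kappa,\sS,\sF,\sG)=\int_0^1\Big(H_\theta(\cdot,\theta_\lambda),\ -H_{\theta\theta}(\cdot,\theta_\lambda)m_\lambda,\ DF(m_\lambda),\ DG(m_{\lambda,T})\Big)d\lambda .
\end{equation}
If the two solutions start from $(t,\mu)$ and $(t,\mu')$, we denote this linear system by $\sL_{(t,\mu,\mu')}$. In particular $\sL_{(t,\mu,\mu)}$ is the linearization of \eqref{MFG}.

\section{The main results}\label{sect-main}

\subsection{The uniqueness and the local well-posedness}

\begin{assum}\label{A1}
(i) $F$ and $G$ are smooth and monotone.

(ii) $H\in C^\infty(\T\times\R^{2+n})$ is concave in $\theta=(z,\gamma,q)$, and $c_0+\frac12|H_q|^2\le H_\gamma\le C_0$.
\end{assum}

Concavity is automatic for \eqref{Ham}. The two inequalities say that the private volatility is bounded below and that both volatilities are bounded above. The set $\{a\ge c_0+\frac12|\beta|^2\}$ is convex, so Lemma \ref{lem-LS} applies to \eqref{avg} with $k=1$ and $j=2$. In particular, the solutions in Definition \ref{def-reg} are unique.

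Monotonicity also makes the equation for $Q$ solvable, as it does for the fixed point in games of controls \cite{CL}. The following lemma is proved in the Appendix.

\begin{lem}\label{lem-Q}
Let Assumption \ref{A1}(ii) hold. Let $K$ be monotone and bounded from $\HH_0^{-l}$ to $\HH^l$ for every $l$, and put $\hat K:=-\pa_xK\pa_x$. Let $\mu\in\cP$ and $\zeta\in\HH^j(\T;\R^{2+n})$, $j\ge2$. Then
\begin{equation}\label{Qeq}
Q=\hat K\big[H_q\big(\cdot,\zeta+(0,0,Q)\big)\mu\big]
\end{equation}
has a unique continuous solution. For every $l\ge1$ the norm $\|Q\|_l$ is bounded in terms of $K$ and $C_0$, and
\begin{equation}\label{Qlip}
\|Q-Q'\|_l\le C\big(\|K-K'\|_{\HH_0^{-2}\to\HH^{l+1}}+|\zeta-\zeta'|_\infty+\|\mu-\mu'\|_{-j}\big),
\end{equation}
where $C$ depends on $l,j,H$ and on bounds for $K,K',\|\zeta\|_j,\|\zeta'\|_j$. The linearization of \eqref{Qeq} in $Q$ is invertible on $\HH^l$, with an inverse bounded in terms of the same quantities.
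\end{lem}

\begin{thm}\label{thm-unique}
Let Assumption \ref{A1} hold, and let $(V,Q)$ be a smooth solution of \eqref{master} with each $V(t,\cdot)$ monotone. Then it is the only classical solution. If $H$ is given by \eqref{Ham}, the following also hold.

(i) The feedback $\alpha^*(X_s,\Theta(s,X_s,m_s))$ is an equilibrium, and every equilibrium has the same state process.

(ii) In the $N$-player game, let $m^i$ be the empirical measure of the players other than $i$. There is a constant $C$, independent of $N$, such that the feedbacks $\alpha^*(X_s^i,\Theta(s,X_s^i,m_s^i))$ form a closed loop $C/N$-Nash equilibrium from every initial time and state.
\end{thm}

\begin{thm}\label{thm-local}
Let Assumption \ref{A1} hold.

(i) There is $\delta_0>0$ such that $[T-\delta_0,T]$ is regular.

(ii) If $[t_0,T]$ is regular, then \eqref{master} has a smooth solution on $[t_0,T]$, and each $V(t,\cdot)$ is monotone. The solutions of \eqref{MFG} satisfy $u_s=V(s,m_s)$ and $\theta_s=\Theta(s,m_s)$. Moreover $DV(t,\mu)\varrho=\phi_t$, where $(\rho,\Phi)$ solves $\sL_{(t,\mu,\mu)}$ with initial value $\varrho$ and zero inputs.

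(iii) If $[t,T]$ is regular with the same bound for all $t>t_0$, then $[t_0,T]$ is regular.
\end{thm}

\subsection{The global well-posedness}

\begin{assum}\label{A2}
$|H_x|\le C_0(1+|\theta|)$, and for every $R$ there is $C_R$ such that, for $|z|\le R$,
\[
|H_z|+|H_{\theta\theta}|+|H_{x\theta}|\le C_R,\qquad|H_{xx}|\le C_R(1+|\theta|).
\]
\end{assum}

\begin{thm}\label{thm-global}
Under Assumptions \ref{A1} and \ref{A2}, for every $T>0$ the master equation \eqref{master} has a unique classical solution on $[0,T]\times\T\times\cP$. This solution is smooth, each $V(t,\cdot)$ is monotone, and the conclusions of Theorem \ref{thm-unique} hold.
\end{thm}

\begin{eg}
(i) Let a player choose any drift $b$ at cost $b^2/2$, and choose $(a,\beta)=(a_0,\beta_0)(x)+r\alpha$, $|\alpha|\le1$, at cost $-\sqrt{1-|\alpha|^2}$. Here $a_0,\beta_0$ are smooth, and these balls lie in $\{a\ge c_0+\frac12|\beta|^2\}$. Then
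\[
H=-\tfrac12z^2+a_0(x)\gamma+\beta_0(x)\cdot q-\sqrt{1+r^2(\gamma^2+|q|^2)}
\]
satisfies the hypotheses.

(ii) Take any bounded family $\mathsf k(\alpha)$ in $\{a\ge c_0+\frac12|\beta|^2\}$, a cost $L$ which is bounded together with all its $x$-derivatives, and a probability measure $\nu$ on the controls. For each $\lambda>0$, the entropy regularized Hamiltonian $H=-\lambda\log\int e^{-(\mathsf k(\alpha)\cdot\theta+L(x,\alpha))/\lambda}\nu(d\alpha)$ satisfies the hypotheses.
\end{eg}

\begin{rem}
The case $H_q\equiv0$ is the periodic version of the global problem in \cite{MZZ1}. There, Assumption \ref{A2} takes the place of the a priori regularity hypothesis, and no strict concavity is needed.

Our proof uses the compactness of $\cP$ in Lemma \ref{lem-cont}, and it uses the dimension of the state in an essential way in Section \ref{sect-global}. We make no claim for the whole line or for states of higher dimension.
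\end{rem}

\section{The global well-posedness: Proof of Theorem \ref{thm-global}}\label{sect-global}

We take Theorems \ref{thm-unique} and \ref{thm-local} for granted. Their proofs do not use this section. The goal is the following a priori estimate.

\begin{thm}\label{thm-apriori}
Under Assumptions \ref{A1} and \ref{A2}, there is a constant $M$, depending only on $H,F,G,T$, such that every regular interval $[t_0,T]\subset[0,T]$ is regular with bound $M$.
\end{thm}

Let $[t_0,T]$ be regular and let $(V,Q)$ be the smooth solution on it. In this section $C$ depends only on $H,F,G,T$. Fix a starting point $(t,x,\mu)$ with $t\ge t_0$. Let $(m,u,v,\theta,\kappa)$ solve \eqref{MFG}, and let $X$ solve \eqref{SDE} with $X_t=x$. The pair $(X,m)$ is Markov. Hence a bound on an expected time integral of a function of $(s,X_s,m_s)$, if it is uniform in the starting point, is also a bound on the corresponding norm $[\,\cdot\,]_I$.

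Let $\Phi=(\phi,\psi)$ be smooth in $x$, let $i\ge1$, and suppose that $\pa_x^i\Phi$ solves \eqref{back} with source $h$. By the It\^o--Wentzell formula, $Y:=\pa_x^i\phi(X)$ satisfies
\begin{equation}\label{IW}
dY=-h(X)\,ds+Z\cdot d(B,W),\qquad Z=\big(\sigma\pa_x^{i+1}\phi,\ \pa_x^i\psi+\beta\pa_x^{i+1}\phi\big)(X).
\end{equation}
The same formula holds for $i=0$. Since $\sigma^2\ge2c_0$ and $\sigma^2+|\beta|^2\le2C_0$, for $i\ge1$ we have
\begin{equation}\label{equiv}
C^{-1}(|Y|+|Z|)\le|\pa_x^{i-1}J\Phi|(X)\le C(|Y|+|Z|).
\end{equation}

\subsection{A bound for $V_{xx}$}

Let $r\ge t$ and let $X_r'$ be $\mathcal G_r$-measurable. Let $X'$ solve \eqref{SDE} with $B'$ in place of $B$ until the first time $\tau$ at which it meets $X$, and set $X'=X$ afterwards. We put $\tau=\infty$ if they never meet. Then $X'$ again solves \eqref{SDE}, for another private Brownian motion. Put $\sd_s:=\operatorname{dist}(X_s,X_s')$.

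\begin{lem}\label{lem-couple}
Suppose that the drifts of $X$ and $X'$ are bounded by $C$, under $\mathbb P$ or under an equivalent measure. Then, under that measure, for $r\le r'\le T$,
\[
\E_r\Big[\tau\wedge r'-r+\sd_{r'}+\sup_{r\le s\le r'}\sd_s^2\Big]\le C\sd_r .
\]
\end{lem}

\begin{proof}
Lift $X'-X$ to a real process $y$ starting in $[0,1)$. Then $\tau$ is its exit time from $(0,1)$, and before $\tau$ its squared volatility is $\sigma(X)^2+\sigma(X')^2+|\beta(X)-\beta(X')|^2\ge4c_0$.

Let $\varphi(y):=\cosh\frac\lambda2-\cosh\lambda(y-\frac12)$. Before $\tau$ the drift of $\varphi(y_s)$ is at most $(C\lambda-2c_0\lambda^2)\cosh\lambda(y_s-\frac12)$, which is at most $-1$ for large $\lambda$. Also $S_s:=\varphi(y_{s\wedge\tau})$ is comparable to $\sd_s$. This bounds the first two terms. For the third, $S$ is a bounded nonnegative supermartingale, and we integrate the inequality $\mathbb P_r(\sup S>c)\le S_r/c$ against $2c\,dc$.
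\end{proof}

\begin{prop}\label{prop-Vxx}
We have $|V_x|+|V_{xx}|+|\kappa|\le C$ and $[\theta(X)]+[\theta_x(X)]\le C$. Moreover, let $Y:=u_{xx}(X)$, let $r\le r'$, and let $c$ be $\mathcal G_r$-measurable with $|c|\le\sup|V_{xx}|$. Then
\begin{align}
|Y_r-c|^2+\E_r\int_r^{r'}|\theta_x(X)|^2ds&\le C\E_r|Y_{r'}-c|^2+C\sqrt{r'-r},\label{Q1}\\
\E_r|Y_{r'}-Y_r|^2&\le C\E_r\int_r^{r'}|\theta_x(X)|^2ds+C\sqrt{r'-r}.\label{Q2}
\end{align}
The same inequalities hold along $X'$.
\end{prop}

\begin{proof}
\emph{Step 1.} Apply \eqref{IW} to $(u,v)$ with $i=1$, and call the resulting pair $(Y^1,Z^1)$. Its source is $h=H_x(\cdot,\theta)+F_x$, so $|h(X)|\le C(1+|Y^1|+|Z^1|)$ by \eqref{equiv}. It\^o's formula for $e^{\lambda s}|Y^1_s|^2$ with large $\lambda$ gives $|V_x|+[\theta(X)]\le C$. From now on we use Assumption \ref{A2} with $R$ equal to this bound. In particular $|\kappa|\le C$.

\emph{Step 2.} Start $X'$ at $(t,x')$, and let $\bar Y:=u_x(X)-u_x(X')$. Before $\tau$, its integrand against $(B,B',W)$ is
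\[
\bar Z=\big(\sigma u_{xx}(X),\ -\sigma u_{xx}(X'),\ (v_x+\beta u_{xx})(X)-(v_x+\beta u_{xx})(X')\big).
\]
Therefore $|\theta(X)-\theta(X')|\le C(|\bar Y|+|\bar Z|)$, and Assumption \ref{A2} gives
\[
|h(X)-h(X')|\le C(|\bar Y|+|\bar Z|)+C\sd_s(1+|\theta(X)|).
\]
Remove the term in $\bar Z$ by a Girsanov transformation with bounded kernel, and let $\hat\E$ be the new expectation. Under the new measure, the drifts of $X,X'$ are still bounded. So is $[\theta(X)]$, because $Y^1$ is bounded and its drift is at most $C(1+|Z^1|)$. Since $\sd_s\le1$ vanishes after $\tau$, \eqref{BMO} and Lemma \ref{lem-couple} yield
\[
|\bar Y_t|\le C\hat\E\Big[\sd_T+\int_t^T\sd_s(1+|\theta(X)|)ds\Big]
\le C\hat\E\Big[\sd_T+\tau\wedge T-t+\int_t^T\sd_s^2|\theta(X)|^2ds\Big]\le C\sd_t .
\]
Thus $|V_{xx}|\le C$.

\emph{Step 3.} Apply \eqref{IW} with $i=2$. The source is
\[
h=H_{\theta\theta}[\theta_x,\theta_x]+2H_{x\theta}\cdot\theta_x+H_{xx}+F_{xx},
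\]
so $|h(X)|\le C_1(1+|\theta(X)|+|Z|^2)$. By Step 1, $\E_r\int_r^{r'}(1+|\theta(X)|)ds\le C\sqrt{r'-r}$.

Let $\chi(y):=\cosh\lambda y-1$, with $\lambda$ so large that $\frac12\chi''-C_1|\chi'|\ge1$. It\^o's formula gives
\[
\chi(Y_r-c)+\E_r\int_r^{r'}|Z|^2ds\le\E_r\chi(Y_{r'}-c)+C\sqrt{r'-r}.
\]
On bounded sets $\chi(y)$ is comparable to $y^2$, and $|\theta_x(X)|\le C(1+|Z|)$. This proves \eqref{Q1}, and hence $[\theta_x(X)]\le C$. It\^o's formula for $|Y_s-Y_r|^2$, together with $|Z|\le C|\theta_x(X)|$, gives \eqref{Q2}.
\end{proof}

\subsection{H\"older continuity in $\mu$}

Put $\Lambda:=1+|\theta_x(X)|$, so that $|\kappa_x(X)|\le C\Lambda$ and $[\Lambda]\le C$. Let $(\rho,\Phi)$ solve $\sL_{(t,\mu,\mu)}$ with zero inputs and $|\varrho|_*<\infty$, and put $K:=DV(t,\mu)$.

We estimate $\rho$ by duality. Let $s>t$, and let $g$ be a function of the increments of $W$ on $[t,s]$ which is bounded in every $\HH^k$. Let $\hat\Phi$ solve \eqref{back} on $[t,s]$ with $f=0$ and $\hat\phi_s=g$. For $p\in\{2,\infty\}$, consider the estimate
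\begin{equation}\label{test}
|\hat\phi_x(t,x)|^2+\E\int_t^s|J\hat\Phi|^2(X)\,dr\le C\big\||g_x|_\infty\big\|_{L^p}^2 .
\end{equation}
Suppose that it holds for all $x,s,g$. By \eqref{dual},
\[
\E\la g,\rho_s\ra=\la\hat\phi_t,\varrho\ra-\E\int_t^s\la J\hat\Phi,\sS J\Phi\ra dr .
\]
Here $0\le\sS\le Cm\,\mathrm{Id}$, and $m$ is the conditional law of $X$ when $x$ is drawn from $\mu$. Use Cauchy--Schwarz, \eqref{diss} and \eqref{test}, and take the supremum over $g$. With $p'$ the conjugate exponent, we obtain
\begin{equation}\label{rhoest}
\sup_s\big\|\|\rho_s\|_{-2}\big\|_{L^{p'}}\le C\big(|\varrho|_*+\la K\varrho,\varrho\ra^{1/2}\big).
\end{equation}

\begin{prop}\label{prop-Holder}
$|V(t,\mu)-V(t,\nu)|_\infty\le C|\mu-\nu|_*^{1/2}$.
\end{prop}

\begin{proof}
We first prove \eqref{test} for $p=\infty$. Assume $|g_x|\le1$. By \eqref{IW} with $i=0$, $\hat\phi(X)$ and $\hat\phi(X')$ are martingales, wherever the two trajectories start. Lemma \ref{lem-couple} then gives $|\hat\phi_x|\le C$ on $[t,s]\times\T$. The bounded process $Y=\hat\phi_x(X)$ has source $\kappa_x\cdot J\hat\Phi$, which is at most $C\Lambda(1+|Z|)$. It\^o's formula for $Y^2$ gives $\E\int|Z|^2\le C+C\E\int\Lambda^2\le C$. This proves \eqref{test}.

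Since $K\varrho(x)=\E[\sG\rho_T(X_T)+\int_t^T\sF\rho_s(X_s)ds]$, \eqref{rhoest} with $p'=1$ yields
\[
|K\varrho|_\infty\le C\big(|\varrho|_*+\la K\varrho,\varrho\ra^{1/2}\big).
\]
Take $\varrho=\mu-\nu$ and integrate along the segment from $\nu$ to $\mu$. By Jensen's inequality,
\[
|V(t,\mu)-V(t,\nu)|_\infty\le C|\varrho|_*+C\la V(t,\mu)-V(t,\nu),\varrho\ra^{1/2}.
\]
The last bracket is at most $C|\varrho|_*$, because $|V_x|\le C$.
\end{proof}

\subsection{Decay of the energy}

The bound $[\Lambda]\le C$ is not enough for Lemma \ref{lem-slice}, which requires smallness on short intervals. The next proposition supplies it.

\begin{prop}\label{prop-decay}
There is a function $\e(\cdot)$ with $\e(0+)=0$, depending only on $H,F,G,T$, such that $[\Lambda]_I\le\e(|I|)$ for every interval $I\subset[t,T]$.
\end{prop}

\begin{proof}
By the Markov property, it suffices to show that
\[
\cE(\delta):=\E\int_t^{(t+\delta)\wedge T}|\theta_x(X)|^2ds\longrightarrow0\quad\text{as }\delta\to0,
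\]
uniformly in $t_0$ and $(t,x,\mu)$. For $t\ge T-\delta_0$ this follows from Theorem \ref{thm-local}(i). Let $t<T-\delta_0$ and $\delta\le\delta_0\wedge\frac12$, and set
\[
r:=t+\delta^{13},\qquad r':=t+\delta,\qquad R:=\delta^{3/2},\qquad A:=\cE(\delta)-\cE(\delta^{13})+\sqrt\delta .
\]
With $Y=u_{xx}(X)$, \eqref{Q2} gives $\E|Y_{r'}-Y_r|^2\le CA$.

\emph{Step 1.} We show that $u_{xx}(r,\cdot)$ is almost constant near $X_r$. For $|y|\le R$, start $X'$ at $(r,X_r+y)$. By Lemma \ref{lem-couple},
\[
\mathbb P(\tau>r')\le CR/(r'-r)\le C\sqrt\delta .
\]
On $\{\tau\le r'\}$ we have $u_{xx}(r',X_{r'}')=Y_{r'}$. Applying \eqref{Q1} along $X'$ with $c=Y_r$, we obtain
\begin{equation}\label{flat}
\E|u_{xx}(r,X_r+y)-Y_r|^2\le C\E|Y_{r'}-Y_r|^2+C\mathbb P(\tau>r')+C\sqrt\delta\le CA .
\end{equation}

\emph{Step 2.} We show that $Y_r$ is almost deterministic. Consider the average
\begin{align*}
\xi(x',\nu)&:=\int_{-R}^RV_{xx}(r,x'+y,\nu)\frac{R-|y|}{R^2}\,dy\\
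&\phantom{:}=R^{-2}\big[V(r,x'+R,\nu)+V(r,x'-R,\nu)-2V(r,x',\nu)\big].
\end{align*}
The first expression and \eqref{flat} give $\E|\xi(X_r,m_r)-Y_r|^2\le CA$. The second expression, Propositions \ref{prop-Vxx} and \ref{prop-Holder}, and \eqref{mHolder} give
\[
\E|\xi(X_r,m_r)-\xi(x,\mu)|^2\le CR^{-4}\E\big[\operatorname{dist}(X_r,x)^2+|m_r-\mu|_*\big]\le C\delta^{-6}\delta^{13/2}=C\sqrt\delta .
\]
Hence the constant $c:=\xi(x,\mu)$ satisfies $\E|Y_r-c|^2\le CA$.

\emph{Step 3.} Apply \eqref{Q1} on $[t,r]$ with this constant. We get $\cE(\delta^{13})\le CA$, and therefore
\[
\cE(\delta^{13})\le\lambda\,\cE(\delta)+\sqrt\delta,\qquad\lambda:=\frac C{C+1}<1 .
\]
Put $\delta_1:=\delta_0\wedge\frac12$ and $\delta_{i+1}:=\delta_i^{13}$. Since $\cE\le C$, iteration gives $\cE(\delta_{i+1})\le C\lambda^i+\sum_{l=1}^i\lambda^{i-l}\sqrt{\delta_l}$. The right side tends to zero and does not depend on $t_0$ or on the starting point.
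\end{proof}

\subsection{A priori Lipschitz continuity of the feedback}

\begin{proof}[Proof of Theorem \ref{thm-apriori}]
\emph{Step 1.} We bound $Q$. By Proposition \ref{prop-decay}, Lemma \ref{lem-slice} applies with $C\Lambda$ in place of $\Lambda$. Applied to $\hat\phi_x(X)$, it proves \eqref{test} for $p=2$. So \eqref{rhoest} holds with $p'=2$.

Let $|\varrho|_*\le1$. The process $\phi_x(X)$ has source $\kappa_x\cdot J\Phi+\pa_x\sF\rho$. Lemma \ref{lem-slice} and \eqref{rhoest} give
\[
|\pa_xK\varrho(x)|^2+\E\int_t^T|J\Phi|^2(X)ds\le C\sup_s\E\|\rho_s\|_{-2}^2\le C\big(1+\la K\varrho,\varrho\ra\big)\le C\big(1+|\pa_xK\varrho|_\infty\big).
\]
Taking the supremum over $x$, we conclude that
\begin{equation}\label{Kest}
|\pa_xK\varrho|_\infty+\E\int_t^T|J\Phi|^2(X)ds+\sup_s\E\|\rho_s\|_{-2}^2\le C .
\end{equation}
The $i$-th component of $Q(t,\mu)$ is $\pa_xK\varrho$ for $\varrho=-\pa_x(\beta^i\mu)$, and $|\pa_x(\beta^i\mu)|_*\le C$. Hence $|\Theta|\le C$. All derivatives of $H$ are therefore bounded along the solution.

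\emph{Step 2.} We bound $\Theta_x$. Let $M(t)$ be the supremum of $1+|\Theta_x|$ over $[t,T]\times\T\times\cP$, and let $M(s):=M(T)$ for $s>T$. These numbers are finite, and $M(T)\le C$. For $\delta>0$ put $M_\delta:=M(t+\delta)+\e(\delta)M(t)$. Splitting the time interval at $t+\delta$ gives $[\Lambda^2]\le CM_\delta$.

The process $u_{xxx}(X)$ has a source bounded by $C(\Lambda|\theta_{xx}(X)|+\Lambda^3)$. By \eqref{equiv}, Lemma \ref{lem-slice} and \eqref{BMO},
\[
|V_{xxx}(t,x,\mu)|^2+\E\int_t^T|\theta_{xx}(X)|^2ds\le C+C\E\Big(\int_t^T\Lambda^2\Lambda\,ds\Big)^2\le CM_\delta^2 .
\]
The same bound holds from any later starting time, since $M$ is nonincreasing. As $|\kappa_{xx}(X)|\le C(|\theta_{xx}(X)|+\Lambda^2)$, it follows that $[\kappa_{xx}(X)]\le CM_\delta$.

For $|\varrho|_*\le1$, the process $\phi_{xx}(X)$ has source $2\kappa_x\cdot\pa_xJ\Phi+\kappa_{xx}\cdot J\Phi+\pa_{xx}\sF\rho$. By \eqref{equiv}, Lemma \ref{lem-slice}, \eqref{BMO} and \eqref{Kest},
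\[
|\pa_{xx}K\varrho(x)|^2\le C+C[\kappa_{xx}(X)]^2\,\E\int_t^T|J\Phi|^2(X)ds\le CM_\delta^2 .
\]
Therefore $|Q_x|\le CM_\delta$ on $[t,T]$. Altogether,
\[
M(t)\le CM(t+\delta)+C\e(\delta)M(t),
\]
with $C$ independent of $\delta$. Fix $\delta$ with $C\e(\delta)\le\frac12$. Iterating at most $T/\delta+1$ times gives $M(t_0)\le C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-global}}

Let $t_*$ be the infimum of those $t\ge0$ for which $[t,T]$ is regular. By Theorem \ref{thm-local}(i), $t_*<T$. By Theorems \ref{thm-apriori} and \ref{thm-local}(iii), $[t_*,T]$ is regular. So \eqref{master} has a smooth solution there, and $V(t_*,\cdot)$ is smooth and monotone.

Suppose that $t_*>0$. Theorem \ref{thm-local}, with horizon $t_*$ and terminal cost $V(t_*,\cdot)$, gives a smooth solution on some $[t_*-\delta,t_*]$. The two pieces together define a coefficient $\kappa(s,x,\mu)$ which is Lipschitz in $(x,\mu)$. Solve the corresponding conditional McKean--Vlasov SDE, and put $u_s=V(s,m_s)$ and $v=-DV\pa_x(\beta m)$. By \eqref{Ito} this solves \eqref{MFG}. Hence $[t_*-\delta,T]$ is regular, a contradiction.

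Thus $t_*=0$, and Theorem \ref{thm-unique} gives the remaining assertions.\qed

\section{The uniqueness: Proof of Theorem \ref{thm-unique}}\label{sect-unique}

Let $(X,m)$ solve the conditional McKean--Vlasov SDE with coefficient $\kappa(s,\cdot,m_s)$ and $m_t=\mu$. Let $\hat X$ be any It\^o process of the form \eqref{SDE}, with coefficient $\hat\kappa$. By It\^o's formula and \eqref{master}, the drift of $V(s,\hat X_s,m_s)$ is
\begin{equation}\label{drift}
\big[\hat\kappa\cdot\Theta-H(\cdot,\Theta)-F\big](s,\hat X_s,m_s).
\end{equation}

For uniqueness we use the doubling argument of Lions \cite{Li}; see also Bertucci \cite{B}. Let $(V',Q')$ be a classical solution. Its coefficients $(b',\sigma',\beta')$ are continuous on a compact metric space, so they are within $\e$ of Lipschitz functions. Let $(X',m')$ solve the conditional McKean--Vlasov SDE with these Lipschitz coefficients and $m'_t=\nu$. For bounded $\hat\kappa$, formula \eqref{drift} holds for $V'(s,\hat X_s,m_s')$ up to an error $O(\e)$.

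Write $\theta=\Theta(s,m_s)$ and $\theta'=\Theta'(s,m'_s)$, and take $\hat X=X$ and $\hat X=X'$ in both formulas. We find
\begin{align*}
\frac d{ds}\E\la V(s,m_s)-V'(s,m_s'),m_s-m_s'\ra
={}&\E\big\la H(\theta')-H(\theta)-H_\theta(\theta)\cdot(\theta'-\theta),m_s\big\ra\\
&+\E\big\la H(\theta)-H(\theta')-H_\theta(\theta')\cdot(\theta-\theta'),m_s'\big\ra\\
&-\E\la F(m_s)-F(m_s'),m_s-m_s'\ra+O(\e).
\end{align*}
The first three terms are nonpositive, and $G$ is monotone. Letting $\e\to0$, we obtain
\[
\la V(t,\mu)-V'(t,\nu),\mu-\nu\ra\ge0 .
\]
Take $\nu=\mu+\lambda(\delta_x-\mu)$, divide by $\lambda$, and let $\lambda\downarrow0$. The function $w:=V(t,\mu)-V'(t,\mu)$ then satisfies $\int w\,d\mu\ge w(x)$ for all $x$. So $w$ is constant when $\mu$ has full support, and by continuity it is constant for every $\mu$.

Thus $V_x=V_x'$ and $\pa_{x\mu}V=\pa_{x\mu}V'$. Lemma \ref{lem-Q} gives $Q=Q'$, so $\kappa=\kappa'$. By \eqref{drift}, $(V-V')(s,X_s,m_s)$ is a martingale which vanishes at $T$. Hence $V=V'$.

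(i) Let $\alpha$ be the stated feedback. Its state process is $X$. By \eqref{drift}, every strategy $(\alpha',X')$ satisfies
\begin{equation}\label{gap}
\cJ(\alpha';m)-\cJ(\alpha;m)=\E\int_t^T\big[\mathsf k(\cdot,\alpha'_s)\cdot\Theta+L(\cdot,\alpha_s')-H(\cdot,\Theta)\big](s,X_s',m_s)\,ds\ge0 .
\end{equation}
So $\alpha$ is an equilibrium. If $\alpha'$ is an equilibrium with flow $m'$, then $\cJ(\alpha;m')-\cJ(\alpha';m')\ge0$. By monotonicity of $F$ and $G$, the sum of this difference and \eqref{gap} is nonpositive. Hence the integrand in \eqref{gap} vanishes, and $\mathsf k(X'_s,\alpha'_s)=\kappa(s,X_s',m_s)$. Pathwise uniqueness gives $X'=X$.

(ii) Let player $i$ use any strategy while the others keep their feedbacks. For $j\ne i$,
\[
\pa_{x_j}\big[V(s,x_i,m^i)\big]=\frac1{N-1}\pa_\mu V(s,x_i,m^i,x_j),\qquad|m^i-m^j|_*\le\frac1{N-1}.
\]
The second derivatives are computed in the same way, and $\kappa$ is Lipschitz in $\mu$. The classical It\^o formula thus shows that $V(s,X_s^i,m_s^i)$ has the drift \eqref{drift}, up to an error $O(1/N)$ which is uniform over strategies. The cost of player $i$ is therefore at least $V(t,X^i_t,m^i_t)-C/N$. Under the stated feedback it is at most $V(t,X^i_t,m^i_t)+C/N$.\qed

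\section{The local well-posedness: Proof of Theorem \ref{thm-local}}\label{sect-local}

Energy estimates control $v$ only in $L^2$ with respect to time. Pointwise bounds come from the following lemma, which is proved in the Appendix.

\begin{lem}\label{lem-vol}
Let $m$ be the conditional law of a solution of \eqref{SDE}. Suppose that $u_s=U(s,m_s)$ satisfies $du=h\,ds+v\cdot dW$ in $\HH^0$, with $h,v$ square integrable.

(i) If $\|U(s,\mu)-U(s,\nu)\|_l\le L_U\|\mu-\nu\|_{-2}$ for all $s,\mu,\nu$, then $\|v\|_l\le CL_U$ a.e., where $C$ depends only on $T$, $n$ and $\sup|\kappa|$.

(ii) If $DU(s,\mu):\HH_0^{-2}\to\HH^0$ exists and is continuous in $(s,\mu)$ in operator norm, then $v_s=-DU(s,m_s)\pa_x(\beta_sm_s)$ a.e.
\end{lem}

\subsection{Existence for short time}

We prove part (i). When the forward volatility depends on the martingale integrand, a contraction argument needs a small terminal Lipschitz constant; compare Fromm-Imkeller \cite{FI}. We therefore subtract $G(m_s)$ from $u_s$.

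For $\mu\in\cP$ and $\|\zeta\|_2\le1$, let $Q$ solve \eqref{Qeq} with $K=DG(\mu)$ and with $\zeta+(G_x,G_{xx},0)(\mu)$ in place of $\zeta$. Define the following functions of $(\mu,\zeta)$:
\begin{gather*}
\vartheta:=(G_x,G_{xx},Q),\qquad\kappa:=H_\theta(\cdot,\vartheta+\zeta),\qquad\kappa^0(\mu):=\kappa(\mu,0),\\
f_1:=\Big(\int_0^1H_\theta(\cdot,\vartheta+\lambda\zeta)d\lambda-\kappa^0\Big)\cdot\zeta,\qquad f_2:=H(\cdot,\vartheta)+F+\cN_\kappa G .
\end{gather*}
By Lemma \ref{lem-Q}, $\vartheta$, $\kappa^0$ and $f_2$ are bounded and Lipschitz from $\HH^{-2}\times\HH^2$ into every $\HH^l$. The same holds for $\kappa$ with values in $\HH^2$. On the ball $\|\zeta\|_2\le\eta\le1$, both factors of $f_1$ are $O(\eta)$ in $\HH^2$. On this ball, $f_1$ is therefore $C\eta$-Lipschitz into $\HH^2$, and $\|f_1\|_3\le C\eta\|\zeta\|_3$ by Moser's inequalities.

Let $\pi$ be the radial projection of $\HH^2$ onto this ball, and let $T-t\le\delta$. Let $\mathcal Z$ be the set of fields $\zeta$ adapted to the increments of $W$ after $t$ which satisfy $[\|\zeta\|_3]^2\le\delta$. By Fatou's lemma it is closed in $L^2(\Omega\times[t,T];\HH^2)$.

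Given $\zeta\in\mathcal Z$, let $m$ be the conditional law for the McKean--Vlasov SDE with the Lipschitz coefficient $\kappa(m_s,\pi\zeta_s)$ and with $m_t=\mu$. Let $\Phi$ solve \eqref{back} with coefficient $\kappa^0(m)$, source $(f_1+f_2)(m,\pi\zeta)$ and $g=0$. For small $\eta$ and $\delta$, Lemma \ref{lem-lin} at level $4$ gives
\begin{equation}\label{small}
\|\phi_s\|_4^2+\E_s\int_s^T\|J\Phi\|_3^2\le C(\eta^2\delta+\delta^2)\le\delta .
\end{equation}
So $\zeta\mapsto J\Phi$ maps $\mathcal Z$ into itself.

Consider two such constructions on a common interval $[s,T]$, and write $\Delta$ for differences. The difference $\Delta m$ solves \eqref{for} with $e=(\Delta\kappa)m'$. Lemma \ref{lem-lin} and Gronwall's lemma give
\[
\E_s\sup\|\Delta m\|_{-2}^2\le C\|\Delta m_s\|_{-2}^2+C\E_s\int_s^T\|\Delta\zeta\|_2^2 .
\]
The difference $\Delta\Phi$ has source $\Delta\kappa^0\cdot J\Phi'+\Delta f_1+\Delta f_2$. By \eqref{BMO} and \eqref{small}, the first term satisfies $\E_s\int\|\Delta\kappa^0\cdot J\Phi'\|_2^2\le C\delta\,\E_s\sup\|\Delta m\|_{-2}^2$. Lemma \ref{lem-lin} at level $3$ now yields
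\begin{equation}\label{contr}
\|\Delta\phi_s\|_3^2+\E_s\int_s^T\|\Delta J\Phi\|_2^2\le C\delta\|\Delta m_s\|_{-2}^2+C(\delta+\eta^2)\E_s\int_s^T\|\Delta\zeta\|_2^2 .
\end{equation}
Fix $\eta$ small. For small $\delta$ the map is a contraction, so it has a fixed point $\zeta=J\Phi$.

Put $U(t,\mu):=\phi_t$, which is deterministic. Applying \eqref{contr} to this fixed point and to the one starting from $(s,\nu)$, we get
\[
\|\phi_s-U(s,\nu)\|_3\le C\sqrt\delta\,\|m_s-\nu\|_{-2}\quad\text{a.s.}
\]
Let $\nu$ run through a countable dense set. It follows that $\phi_s=U(s,m_s)$, and that $U$ is $C\sqrt\delta$-Lipschitz. Lemma \ref{lem-vol}(i) gives $\|\psi\|_3\le C\sqrt\delta$. Together with \eqref{small}, this shows that $\|\zeta\|_2\le C\sqrt\delta\le\eta$ for small $\delta$. Hence $\pi\zeta=\zeta$.

Finally set $u:=G(m)+\phi$ and $v:=-DG(m)\pa_x(\beta m)+\psi$. Then $J(u,v)=\vartheta+\zeta$, which is bounded in $\HH^2$. Moreover
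\[
\kappa^0\cdot\zeta+f_1+f_2=H(\cdot,\vartheta+\zeta)+F+\cN_\kappa G .
\]
By \eqref{Ito}, $(m,u,v)$ solves \eqref{MFG}.\qed

\subsection{The regularity in $x$}

From now on $[t_0,T]$ is regular with bound $M$, and constants may depend on $M$. Define $V(t,\mu):=u_t$. As above, compare a solution with the one starting from $(s,\nu)$, now using \eqref{LSest} with $j=2$. This shows that $u_s=V(s,m_s)$.

\begin{lem}\label{lem-x}
For every $k$, $\|u\|_k+\|v\|_k\le C_k$ a.e., uniformly in the starting point.
\end{lem}

\begin{proof}
We know that $\|\theta\|_1\le C$. Assume that $\|\theta\|_k\le C$ for some $k\ge1$. Then $\kappa$ and the coefficient $\bar\kappa$ in \eqref{avg} are $k$-regular.

The pair $(u_x,v_x)$ solves \eqref{back} at level $k$, with the source $H_x(\cdot,\theta)+F_x$, which is bounded in $\HH^k$. By Lemma \ref{lem-lin} it is a solution at level $k+1$, and $[\|\theta\|_{k+1}]\le C$.

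Next, $(u_{xx},v_{xx})$ solves \eqref{back} at level $k$. Its source is $F_{xx}$ plus a smooth function of the bounded quantities $(x,\theta,\theta_x)$. By Moser's inequality, the $\HH^k$ norm of this source is at most $C(1+\|\theta\|_{k+1})$. Lemma \ref{lem-lin} at level $k+1$ gives
\[
\|u_{xx}\|_{k+1}+[\|\theta\|_{k+2}]\le C,\qquad\text{and hence}\qquad[\|\bar\kappa\|_{k+2}]\le C .
\]

Let $(\rho,\Phi)$ be the difference of the solutions from $(t,\mu)$ and $(t,\mu')$. By \eqref{LSest},
\[
\E\big[\nn{\rho}_{-2}^2+\nn{\Phi}_{k+1}^2\big]\le C\|\mu-\mu'\|_{-2}^2 .
\]
The pair $\pa_x^{k+1}\Phi$ solves \eqref{back} at level $1$, with coefficient $\bar\kappa$ and sources
\[
f_1=\sum_{i=1}^k\binom{k+1}i\pa_x^i\bar\kappa\cdot\pa_x^{k+1-i}J\Phi+\pa_x^{k+1}\sF\rho,\qquad f_2=\pa_x^{k+1}\bar\kappa\cdot J\Phi .
\]
Here $\|f_1\|_0\le C(\|J\Phi\|_k+\|\rho\|_{-2})$ and $\|f_2\|_1\le C\|\bar\kappa\|_{k+2}\|J\Phi\|_1$. Lemma \ref{lem-lin} and \eqref{BMO} give
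\[
\|V(t,\mu)-V(t,\mu')\|_{k+2}\le C\|\mu-\mu'\|_{-2}.
\]
By Lemma \ref{lem-vol}(i), $\|v\|_{k+2}\le C$. Thus $\|\theta\|_{k+1}\le C$, which closes the induction. Finally, $u$ itself is bounded because its drift and its terminal value are bounded.
\end{proof}

Lemma \ref{lem-LS} now applies to \eqref{avg} at every level $j\ge2$. Also $V(t,\mu)=\E V(t+\delta,m_{t+\delta})+O(\delta)$ in every $\HH^l$. By \eqref{mHolder}, $V$ is therefore continuous in $(t,\mu)$.

\begin{proof}[Proof of Theorem \ref{thm-local}(iii)]
Let $t_i\downarrow t_0$ and consider the solutions starting from $(t_i,\mu)$. For $i'>i$, \eqref{mHolder} and \eqref{LSest} bound the squared distance between two of them on $[t_i,T]$ by $C(t_i-t_0)$. They therefore converge, on each $[t,T]$ with $t>t_0$, to a solution which satisfies the bound $M$ and the bounds of Lemma \ref{lem-x}. Since all its coefficients are bounded, $(m,u)$ extends continuously to $t_0$, and $m_{t_0}=\mu$ by \eqref{mHolder}.
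\end{proof}

\subsection{The first derivative in $\mu$}

For $\pp=(t,\mu,\mu')\in[t_0,T]\times\cP^2$, let $(\rho,\Phi)$ solve $\sL_\pp$ with initial value $\varrho$ and zero inputs. Put $K_\pp\varrho:=\phi_t$.

\begin{lem}\label{lem-cont}
Let $j,l\ge2$. The operator $K_\pp:\HH_0^{-j}\to\HH^l$ is norm continuous in $\pp$. Moreover there is a function $\omega$ with $\omega(0+)=0$, independent of $\pp$, such that
\begin{equation}\label{UI}
\E\int_t^{(t+\delta)\wedge T}\|J\Phi\|_l^2ds\le\omega(\delta)\|\varrho\|_{-j}^2 .
\end{equation}
\end{lem}

\begin{proof}
We may assume that $l\ge j+2$. Let $\pp_i\to\pp$, and let $\varrho_i\to\varrho$ in $\HH^{-j-1}$. Denote the corresponding solutions by $(\rho^i,\Phi^i)$.

By \eqref{mHolder} and \eqref{LSest} on $[t\vee t_i,T]$, the underlying solutions of \eqref{MFG} converge. So the coefficients \eqref{avg}, which are uniformly bounded, converge in measure on $\Omega\times(t,T]$. The convergence holds in every $\HH^k$ for $\bar\kappa$, in $\HH^{-1}$ for $\sS$, and in operator norm for $\sF$ and $\sG$.

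Extend $(\rho,\phi,\psi)$ to times before $t$ by the deterministic value $(\varrho,\phi_t,0)$. Then $(\rho^i-\rho,\Phi^i-\Phi)$ solves $\sL_{\pp_i}$ on $[t_i,T]$, with the initial value $\varrho_i-\rho_{t_i}$, which tends to zero. Before time $t$ its inputs are bounded. After time $t$ they are differences of coefficients applied to the fixed pair $(\rho,\Phi)$. By dominated convergence $\E\Gamma_{l+1}\to0$, and we can apply \eqref{LSest}. This proves that
\[
(\pp,\varrho)\longmapsto\big(\phi_t,\ J\Phi\,1_{[t,T]}\big)\in\HH^l\times L^2(\Omega\times[t_0,T];\HH^l)
\]
is continuous when $\varrho$ carries the $\HH^{-j-1}$ norm.

The set of parameters $\pp$ is compact, and the unit ball of $\HH_0^{-j}$ is compact in $\HH^{-j-1}$. On their product the map is uniformly continuous, which gives the first assertion. Its range is compact, so the functions $\|J\Phi\|_l^2$ are uniformly integrable. This gives \eqref{UI}.
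\end{proof}

Since $V(t,\mu)-V(t,\mu')=K_{(t,\mu,\mu')}(\mu-\mu')$, the derivative $DV(t,\mu)=K_{(t,\mu,\mu)}$ exists and is continuous. It is monotone by \eqref{diss}, and hence so is $V(t,\cdot)$.

Define $Q(t,\mu)$ by Lemma \ref{lem-Q} with $K=DV(t,\mu)$ and $\zeta=(V_x,V_{xx},0)$, and put $\Theta:=(V_x,V_{xx},Q)$. By Lemma \ref{lem-vol}(ii), $v_x$ solves the same equation at $(s,m_s)$. Hence $\theta_s=\Theta(s,m_s)$ a.e.

\begin{lem}\label{lem-Lp}
For $j\ge2$ and $p>2$, the solution of $\sL_\pp$ with inputs satisfies
\[
\E\big[\nn{\rho}_{-j}^p+\nn{\Phi}_j^p\big]\le C\big(\|\varrho\|_{-j}^p+\E\Gamma_j^{p/2}\big).
\]
\end{lem}

\begin{proof}
By uniqueness for \eqref{MFG}, conditionally on $\cF_s$ the system on $[s,T]$ is $\sL_{(s,m_s,m_s')}$. Split its solution into the part with zero inputs and the part with zero initial value. For $s\in I=[r,r+\delta]\subset[t,T]$, \eqref{UI} and \eqref{LSest} give
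\[
\E_s\int_s^{r+\delta}\|J\Phi\|_1^2\le2\omega(\delta)\|\rho_s\|_{-j}^2+C\E_s\Gamma_j .
\]
Assume that $\rho_r\in L^p(\Omega;\HH^{-j})$. Let $\tau$ be the first time in $I$ at which $\|\rho\|_{-j}\ge R$, or $r+\delta$ if there is none. Put
\[
S:=\sup_{[r,\tau]}\|\rho\|_{-j}^2,\qquad A:=\int_r^\tau\|J\Phi\|_1^2ds .
\]
Then $S\in L^{p/2}$. With all norms taken in $L^{p/2}(\Omega)$, Garsia's lemma and the last assertion of Lemma \ref{lem-lin} give
\[
\|A\|\le C\big(\omega(\delta)\|S\|+\|\Gamma_j\|\big),\qquad
\|S\|\le C\big(\big\|\|\rho_r\|_{-j}^2\big\|+\|A\|+\|\Gamma_j\|\big).
\]
For small $\delta$ we absorb $\|S\|$, let $R\to\infty$, and iterate over a partition of $[t,T]$. This bounds $\sup\|\rho\|_{-j}$ in $L^p$. The other terms are then bounded by \eqref{LSest} on $[s,T]$, Doob's inequality and Garsia's lemma.
\end{proof}

\begin{lem}\label{lem-Theta}
For every $l\ge2$, $\|\Theta(t,\mu)-\Theta(t,\mu')\|_l\le C\|\mu-\mu'\|_{-l}$.
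\end{lem}

\begin{proof}
For $\eta>0$ let
\[
L_\eta(t):=\sup_{s\in[t,T],\ \mu,\mu'\in\cP}\frac{\|\Theta(s,\mu)-\Theta(s,\mu')\|_l}{\|\mu-\mu'\|_{-l}+\eta},
\]
with $L_\eta(t):=0$ for $t>T$. This is finite because $\Theta$ is bounded in $\HH^l$.

Let $\|\varrho\|_{-2}\le1$. Let $(\rho,\Phi)$ and $(\rho',\Phi')$ solve $\sL_{(t,\mu,\mu)}$ and $\sL_{(t,\mu',\mu')}$, both with initial value $\varrho$ and zero inputs. Their difference solves $\sL_{(t,\mu,\mu)}$ with zero initial value and with the inputs
\[
e=\Delta\kappa\,\rho'-\Delta\sS\,J\Phi',\qquad f=\Delta\kappa\cdot J\Phi'+\Delta\sF\rho',\qquad g=\Delta\sG\rho_T'.
\]
Put $S:=\sup_s\|m_s-m_s'\|_{-l}+\eta$. Since $\theta_s=\Theta(s,m_s)$,
\[
\|e_s\|_{-l}+\|f_s\|_l\le C(1+L_\eta(s))\,S\,\big(\|\rho'_s\|_{-2}+\|J\Phi'_s\|_l\big),\qquad\|g\|_{l+1}\le CS\|\rho_T'\|_{-2}.
\]
By Lemma \ref{lem-Lp}, $\|S\|_{L^4}\le C(\|\mu-\mu'\|_{-l}+\eta)$, and $\nn{\rho'}_{-2}+\nn{\Phi'}_{l+1}$ is bounded in $L^4$. By Garsia's lemma and the conditional form of \eqref{UI}, the $L^2$ norm of $\int_t^{(t+\delta)\wedge T}\|J\Phi'\|_l^2$ is at most $C\omega(\delta)$. Now \eqref{LSest} at level $l+1$ gives
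\[
\|DV(t,\mu)\varrho-DV(t,\mu')\varrho\|_{l+1}\le C\big(\|\mu-\mu'\|_{-l}+\eta\big)\Big(1+L_\eta(t+\delta)+\sqrt{\delta+\omega(\delta)}\,L_\eta(t)\Big).
\]
Insert this in \eqref{Qlip}. We obtain
\[
L_\eta(t)\le C\big(1+L_\eta(t+\delta)\big)+C\sqrt{\delta+\omega(\delta)}\,L_\eta(t),
\]
with $C$ independent of $\eta$ and $\delta$. Choose $\delta$ small, iterate, and let $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-local}(ii)}

\emph{Step 1.} We show that $V$ is smooth in $\mu$. Fix $t$, and let $\Xi^0(\mu)=(m,u,v)$ be the solution of \eqref{MFG}. Let $\Xi^i(\mu)[\varrho_1,\dots,\varrho_i]$ solve the system obtained by differentiating \eqref{MFG} formally $i$ times. This system is $\sL_{(t,\mu,\mu)}$. For $i=1$ it has initial value $\varrho_1$ and zero inputs. For $i\ge2$ it has zero initial value, and its inputs are built from $\Xi^1,\dots,\Xi^{i-1}$.

Fix $j\ge2$ and put $\Delta\mu:=\mu'-\mu$. A \emph{term of order $i$} is one of
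\[
\Xi^i(\mu),\qquad\frac{\Xi^{i-1}(\mu')-\Xi^{i-1}(\mu)}{\|\Delta\mu\|_{-j}},\qquad
\frac{\Xi^{i-2}(\mu')-\Xi^{i-2}(\mu)-\Xi^{i-1}(\mu)[\,\cdot\,,\Delta\mu]}{\|\Delta\mu\|_{-j}^2}\quad(i\ge2),
\]
evaluated at directions in the unit ball of $\HH_0^{-j}$. We call these terms of the first, second and third kind, and we write $(\rho,\Phi)$ for the components of a term. We prove the following two statements by induction, for every $j$ and uniformly in $t,\mu,\mu'$ and the directions.
\begin{itemize}
\item[$(\mathrm E_i)$] There is $j'$ such that, for terms of order at most $i$, $\nn{\rho}_{-j'}+\nn{\Phi}_l$ is bounded in $L^p$ for all $l,p$.
\item[$(\mathrm U_i)$] For terms of order at most $i$, $\operatorname{ess\,sup}_s\|J\Phi_s\|_l$ is bounded in $L^p$ for all $l,p$.
\end{itemize}

Lemma \ref{lem-Lp} gives $(\mathrm E_1)$. Lemma \ref{lem-Theta} gives $(\mathrm U_1)$ for the second kind. For the first kind, take $\varrho=\nu-\nu'$ with $\nu,\nu'\in\cP$. By the proof of Lemma \ref{lem-cont}, $\Xi^1(\mu)[\varrho]$ is the limit as $\lambda\downarrow0$ of
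\begin{equation}\label{quot}
\lambda^{-1}\big[\Xi^0(\mu+\lambda(\nu-\mu))-\Xi^0(\mu+\lambda(\nu'-\mu))\big].
\end{equation}
The bound passes to the limit by Fatou's lemma. Multiples of such $\varrho$ are dense in $\HH_0^{-j}$, so $(\mathrm U_1)$ follows.

Let $i\ge2$, and assume $(\mathrm E_{i-1})$ and $(\mathrm U_{(i-2)\vee1})$. Apply the chain rule and Taylor's formula to the nonlinear terms $H_\theta(\cdot,\theta)m$, $H(\cdot,\theta)$, $F(m)$ and $G(m)$. They show that each term of order $i$ solves $\sL_{(t,\mu,\mu)}$ with zero initial value. Its inputs are finite sums of multilinear expressions in the components $\rho$ and $J\Phi$ of at least two terms, whose orders add up to $i$. The coefficients of these expressions are bounded by Lemma \ref{lem-x}. Distributions enter only as arguments of derivatives of $F$ and $G$, or one at a time in $e$, multiplied by smooth functions.

If $i=2$, both factors have order one. If $i\ge3$, at most one factor has order $i-1$. Estimate that factor by $(\mathrm E_{i-1})$, and all the other factors uniformly in time. By H\"older's inequality, $\Gamma_l$ is bounded in every $L^p$ for all large $l$. Thus $\Xi^i$ is well defined, and Lemma \ref{lem-Lp} gives $(\mathrm E_i)$.

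It remains to deduce $(\mathrm U_{i-1})$ from $(\mathrm E_i)$ for $i\ge3$. At the initial time, $(\mathrm E_i)$ says that $V(t,\cdot)$ has $i-1$ derivatives, which are bounded and Lipschitz in all the Sobolev norms, uniformly in $t$. By Lemma \ref{lem-Q} and implicit differentiation of \eqref{Qeq}, $\Theta(t,\cdot)$ has $i-2$ such derivatives.

Differentiate the identity $\theta_s=\Theta(s,m_s)$ in $\mu$ a total of $i-2$ times. This expresses the $J\Phi$ component of $\Xi^{i-2}$ through derivatives of $\Theta$ and through $\rho$ components, which $(\mathrm E_i)$ controls uniformly in time. So $(\mathrm U_{i-1})$ holds for the second kind. A term of the third kind is an average of terms of the second kind along a segment. A term of the first kind is a limit of quotients as in \eqref{quot}, because the terms of the third kind of order $i$ are bounded. This proves $(\mathrm U_{i-1})$ and completes the induction.

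\emph{Step 2.} By Step 1, $V$ and $Q$ have derivatives of all orders in $(x,\mu)$, bounded uniformly in $t$. Both functions are continuous in $t$. By the Arzel\`a--Ascoli theorem, all these derivatives are jointly continuous. The backward equation in \eqref{MFG} gives
\[
V(t,\mu)=\E\Big[V(t+\delta,m_{t+\delta})+\int_t^{t+\delta}\big(H(\cdot,\Theta(s,m_s))+F(m_s)\big)ds\Big].
\]
Apply \eqref{Ito} to $V(t+\delta,\cdot)$, divide by $\delta$, and let $\delta\downarrow0$. The right derivative of $V$ in $t$ equals $-H(\cdot,\Theta)-F-\cN_\kappa V$. This function is continuous, so $V$ is $C^1$ in $t$ and \eqref{master} holds. Differentiating \eqref{master} and \eqref{Qeq} repeatedly gives all higher derivatives in $t$. The other assertions of part (ii) were proved above.\qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem-lin}]
Since $2a-|\beta|^2\ge2c_0$ and $\beta$ is bounded, there is $c>0$ such that
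\[
2ay^2+2y\,\beta\cdot w+|w|^2\ge2c(y^2+|w|^2),\qquad y\in\R,\ w\in\R^n .
\]
For $2\le i\le k+1$, Leibniz's rule and $\HH^1\subset L^\infty$ give
\[
\|\pa_x^{i-1}(\kappa\cdot J\Phi)-\kappa\cdot\pa_x^{i-1}J\Phi\|_0\le C\|J\Phi\|_{i-2}.
\]
After one integration by parts we obtain, for $0\le i\le j$,
\[
2\la\pa_x^i\phi,\pa_x^i(\kappa\cdot J\Phi)\ra-\|\pa_x^i\psi\|_0^2
\le-c\big(\|\pa_x^{i+1}\phi\|_0^2+\|\pa_x^i\psi\|_0^2\big)+C\|\phi\|_i^2+C\sum_{l<i}\|\pa_x^l\psi\|_0^2 .
\]
Give $\HH^j$ the equivalent inner product $(\phi,\phi)_j:=\sum_{i\le j}\lambda^i\|\pa_x^i\phi\|_0^2$, with $\lambda$ small, and give $\HH^{-j}$ the dual one. Summing over $i$,
\begin{equation}\label{Garding}
2(\phi,\kappa\cdot J\Phi)_j-(\psi,\psi)_j\le-c'\big(\|\phi\|_{j+1}^2+\|\psi\|_j^2\big)+C\|\phi\|_j^2 .
\end{equation}
Let $\phi$ be the Riesz representative of $\rho\in\HH^{1-j}$, and maximize the left side over $\psi$. This gives
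\begin{equation}\label{Garding2}
2\big(\rho,\pa_{xx}(a\rho)-\pa_x(b\rho)\big)_{-j}+\big(\pa_x(\beta\rho),\pa_x(\beta\rho)\big)_{-j}\le-c''\|\rho\|_{1-j}^2+C\|\rho\|_{-j}^2 .
\end{equation}
These are the coercivity conditions for \eqref{back} in the triple $\HH^{j+1}\subset\HH^j\subset\HH^{j-1}$ and for \eqref{for} in the triple $\HH^{1-j}\subset\HH^{-j}\subset\HH^{-1-j}$. A linear equation with bounded, progressively measurable, coercive operators has a unique solution for square integrable data, and It\^o's formula holds for its squared norm. See Krylov-Rozovskii \cite{KR} for forward equations and Du-Meng \cite{DuM} for backward ones.

The two estimates follow from this formula, \eqref{Garding}, \eqref{Garding2}, and the Burkholder and Gronwall inequalities. The source $f_2$ contributes at most $C\sup\|\phi\|_j\int\|f_2\|_j$, and it is included by approximation. Polarizing It\^o's formula gives \eqref{dual}.

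Finally, if $\beta$ is bounded in every $\HH^k$, an integration by parts gives
\[
|(\rho,\pa_x(\beta\rho))_{-j}|=|(\phi,\beta\phi_x)_j|\le C\|\rho\|_{-j}^2 .
\]
The martingale part of $(\rho,\rho)_{-j}$ then has an integrand bounded by $C\|\rho\|_{-j}(\|\rho\|_{-j}+\|e\|_{1-j})$. The Burkholder and Gronwall inequalities give the $L^p$ estimate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-Q}]
Since $|H_q|^2\le2C_0$, the right side of \eqref{Qeq} maps $C(\T;\R^n)$ continuously into a set which is bounded in every $\HH^l$. Schauder's theorem gives a solution and its bounds.

For two solutions, $R:=Q-Q'$ satisfies $R+\hat K[\sS R]=r$. Here $\sS\ge0$ is $\mu$ times an average of $-H_{qq}$, and $\|r\|_l$ is bounded by the right side of \eqref{Qlip}. For every finite measure $\nu$ we have $\la\hat K\nu,\nu\ra=\la K\pa_x\nu,\pa_x\nu\ra\ge0$. Pairing the equation with $\sS R$ therefore gives
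\[
\la R,\sS R\ra\le\la r,\sS R\ra,\qquad\text{and so}\qquad\la R,\sS R\ra\le C|r|_\infty^2 .
\]
Hence $\sS R$ has total variation at most $C|r|_\infty$, and $\|R\|_l\le C\|r\|_l$. This proves uniqueness and \eqref{Qlip}. The linearization has the same form $\mathrm{Id}+\hat K\sS$ and obeys the same estimate. It is a compact perturbation of the identity, so it is invertible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-vol}]
Write $\Delta W:=W_{s+\delta}-W_s$. Let $A$ be an It\^o process in a Hilbert space with square integrable coefficients. As $\delta\downarrow0$, $\delta^{-1}\E_s[(A_{s+\delta}-A_s)\Delta W]$ converges in $L^2(ds\times d\mathbb P)$ to the integrand of $A$ against $W$.

Both $u_s$ and $U(s+\delta,m_s)$ are $\cF_s$-measurable. Hence $v_s$ is the limit of
\[
\delta^{-1}\E_s\big[\big(U(s+\delta,m_{s+\delta})-U(s+\delta,m_s)\big)\Delta W\big].
\]
In case (i), the $\HH^l$ norm of this expression is at most $CL_U$ by \eqref{mHolder}. In case (ii), it differs by $o(1)$ from $DU(s,m_s)\,\delta^{-1}\E_s[(m_{s+\delta}-m_s)\Delta W]$. The last factor is bounded in $\HH^{-2}$, and it converges to $-\pa_x(\beta_sm_s)$ in $L^2(ds\times d\mathbb P;\HH^{-3})$. It therefore converges weakly in $L^2(ds\times d\mathbb P;\HH^{-2})$, which identifies $v$.
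\end{proof}

\end{document}
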